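# The Choiceless Complexity of Conjunctive Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

Göbel, Goldberg and Roth showed that the Weisfeiler–Leman (WL) dimension of counting answers to a connected conjunctive query with free variables is its semantic extension width $w$. We prove that the same parameter governs the running time of all *choiceless* algorithms with counting. Such algorithms may build arbitrary data structures, but may not break the symmetries of their input.

For every conjunctive query, and every linear combination of conjunctive queries, the optimal choiceless running time on $n$-vertex graphs lies between $n^{\Omega(w/\log w)}$ and $n^{O(w)}$. No complexity assumption is used. Thus the dichotomies of Grohe, of Dalmau and Jonsson, and of Chen and Mengel hold unconditionally in Choiceless Polynomial Time for queries on graphs, and so does the quantitative lower bound of Marx. The exponent is $\Theta(w)$ for cliques, induced subgraph counts, dominating sets, and queries whose extension excludes a fixed minor. For join queries of unbounded arity we obtain the exponent $\Omega(\mathsf{subw}^{1/4})$, where $\mathsf{subw}$ is the submodular width.

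The proof uses a commutator argument from the recent separation of Choiceless Polynomial Time from polynomial time. We apply it to a parity system on a complete graph, prove hardness exponential in the number of bits of that system, and route the system through the query.

## 1 Introduction

The Weisfeiler–Leman algorithm is the usual yardstick for computation on graphs whose vertices have no names. Göbel, Goldberg and Roth [GGR24] determined which dimension it needs in order to count the answers to a conjunctive query. They also observed that, if $\mathrm{FPT}\neq\mathrm{W}[1]$, bounded dimension characterises the tractable classes of queries. This suggests that the WL-dimension measures the difficulty of the query itself, and not only a weakness of one algorithm. The existing evidence has two gaps.

- **(I)** Lower bounds for WL use the graphs of Cai, Fürer and Immerman [CFI92]. For a fixed query these graphs have constant size, so they give no bound on running time. Moreover, a symmetric algorithm that can create new objects distinguishes such graphs in polynomial time, at least when the base graph is ordered [DRR08].
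- **(II)** Lower bounds for general algorithms are conditional. The dichotomies [Gro07, DJ04, CM15] assume $\mathrm{FPT}\neq\mathrm{W}[1]$ or its counting analogue. The quantitative bounds of Marx [Mar10, Mar13] assume the Exponential Time Hypothesis, a refutation of which was announced in October 2026 [OAI26b].

We therefore ask: *can an algorithm that respects the symmetries of its input, but is otherwise free, count answers much faster than the WL-dimension suggests?*

### 1.1 Choiceless Programs and Semantic Extension Width

The standard model for such algorithms is that of Blass, Gurevich and Shelah [BGS99]. A *choiceless program* computes with nested finite sets of vertices. It can loop over a set in parallel and count its elements, but it cannot pick an arbitrary element. Polynomially bounded programs form Choiceless Polynomial Time with counting (CPT), which contains every fixed level of WL and also Deep Weisfeiler–Leman [GSW21].

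The *cost* of a run counts its evaluation steps and the objects it creates (Definition 7). The *choiceless exponent* $\kappa(f)$ of a graph parameter $f$ is the infimum of all $\kappa$ such that some program computes $f$ at cost $O(n^\kappa)$.

We use the notation of [GGR24]. A conjunctive query is a graph $H$ with a set $X\subseteq V(H)$ of free variables. Its *extension* $\Gamma(H,X)$ is $H$ with an edge added between any two free variables that have neighbours in the same component of $H-X$. Its *semantic extension width* $\mathsf{sew}$ is the treewidth of the extension of a counting minimal equivalent query.

A *quantum query* $Q$ is a linear combination of counting minimal queries, and $\mathsf{hsew}(Q)$ is the largest $\mathsf{sew}$ among them. Single queries, unions of queries, subgraph counts and induced subgraph counts are all quantum queries [CM16, CDM17, DRW19]. If the constituents are connected and have free variables, then $\mathsf{hsew}(Q)$ is the WL-dimension of $Q$ [GGR24].

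### 1.2 Our Contributions

**Theorem 1.** *There are absolute constants $a,b>0$ such that every quantum query $Q$ with $w=\mathsf{hsew}(Q)\ge2$ satisfies*
$$a\,\frac{w}{\log w}\;\le\;\kappa(Q)\;\le\;b\,w .$$

The lower bound allows a different program for each query. It also allows arbitrary, even uncomputable, operations on numbers and strings. No advance in algorithms for ordered data can therefore affect it.

**An unconditional dichotomy.** For a class $\Psi$ of queries, the problem $\#\mathrm{CQ}(\Psi)$ asks for the number of answers to a query from $\Psi$, given as a string, in an unordered graph.

**Corollary 2.** *For every class $\Psi$ of counting minimal queries, the following are equivalent:*

1. *$\Psi$ has bounded semantic extension width;*
2. *$\#\mathrm{CQ}(\Psi)$ is in CPT;*
3. *the choiceless exponents of the queries in $\Psi$ are bounded.*

*For connected queries with free variables, these conditions hold if and only if $\Psi$ has bounded WL-dimension.*

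Taking $X=\emptyset$ gives the choiceless form of Grohe's theorem, and $X=V(H)$ that of the theorem of Dalmau and Jonsson.

**Tight exponents.** In several central cases the logarithm disappears.

**Corollary 3.** *The choiceless exponent is $\Theta(k)$ for detecting or counting $k$-cliques, for counting the induced copies of any $k$-vertex graph, for counting answers to the $k$-star query, and for counting dominating sets of size $k$. It is $\Theta(\mathsf{sew})$ for counting minimal queries whose extension excludes a fixed minor, with constants depending on that minor.*

**Relational structures.** The *Boolean join query* of a hypergraph has one variable for each vertex and a separate relation symbol for each edge. Let $N$ denote the number of elements and tuples of the input.

**Theorem 4.** *There is a constant $a'>0$ with the following property. Let $F$ be a hypergraph without isolated vertices and of submodular width $w$. No choiceless program decides the Boolean join query of $F$ at cost $O(N^\kappa)$ with $\kappa<a'w^{1/4}$.*

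This is the exponent that Marx [Mar13] obtained from the Exponential Time Hypothesis.

**Earlier work and methods.** Unconditional bounds in terms of treewidth are known for bounded-depth circuits [LRR17], symmetric algebraic circuits [DPS25] and factorised representations [BV25]. We know of none for choiceless programs with counting.

The closest work is the proof by OpenAI [OAI26a] that CPT does not capture polynomial time, since extended to stronger logics [LV26]. It concerns linear systems on a three-dimensional grid that grows with the input. From it we take the idea of attaching Heisenberg groups to short cycles and using commutators to bound supports. Lemma 16 is our version of that argument. Transferring computations along supports goes back to [BGS99, DRR08], routing an instance through a pattern to [Mar10], and removing colours by cloning to [DRW19, GGR24].

Three further ingredients give bounds on the exponent of a fixed query.

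- We use the triangles of a complete graph $K_t$, each with an $m$-bit label. Their expansion, familiar from Linial and Meshulam [LM06], yields hardness $2^{\Omega(mt^3)}$ for a system with $\Theta(mt^3)$ bits. We keep $t$ fixed and let $m$ grow.
- Our supports are canonical and monotone. This gives a transfer theorem with no loss in the number of variables of the program. Such a loss would be fatal here, since the query is itself a first-order formula.
- The hard instances belong to a family that is closed under the reductions needed for quantified variables and for linear combinations.

### 1.3 Discussion and Outlook

Our bounds say nothing about algorithms that use an ordering of the vertices. Within the choiceless model, we do not remove the factor $\log w$ in general. It is inherent in routing through bounded-degree expanders, as it is for the conditional bounds [CDNW24]. Whether $\kappa(Q)=\Theta(\mathsf{hsew}(Q))$ always holds remains open. For unbounded arity we prove only the lower bound. We have not optimised constants.

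### 1.4 Organisation of the Paper

Section 2 fixes the model and collects facts about queries and flows. Section 3 gives the upper bound. Section 4, which contains most of the work, gives the lower bound. Section 5 derives the results stated above.

## 2 Preliminaries

### 2.1 Conjunctive Queries

Graphs are finite and simple. An *answer* to $\varphi=(H,X)$ in $G$ is a map $X\to V(G)$ that extends to a homomorphism $H\to G$. We write $\varphi(G)$ for the number of answers. A query is *counting minimal* if no proper subgraph, with the same free variables, defines the same function.

A quantum query is a finite sum $Q=\sum_i d_i\varphi_i$, with non-zero rational coefficients and pairwise non-isomorphic counting minimal *constituents* $\varphi_i$. We allow constituents that are disconnected or have no free variables. The next two facts are known; see [DRW19, GGR24].

**Lemma 5.** *If $(H,X)$ is counting minimal, then every endomorphism of $H$ that maps $X$ onto $X$ is an automorphism.*

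*Proof.* Some power of the endomorphism is idempotent. This power fixes $X$ pointwise, so its image has the same answers as $H$ in every graph. By minimality the image is all of $H$. ∎

**Lemma 6.** *For $\Gamma=\Gamma(H,X)$ we have $\mathsf{tw}(\Gamma)\le\mathsf{tw}(H)+\mathsf{tw}(\Gamma[X])+1$.*

*Proof.* Take an optimal tree decomposition of $\Gamma[X]$. For each component $C$ of $H-X$, its neighbourhood $N(C)\subseteq X$ is a clique and so lies in a bag. Attach to this bag an optimal decomposition of $C$, with $N(C)$ added to all its bags. ∎

### 2.2 Choiceless Programs

We use the formulation by iterated terms [Ros10]. The elements of the input structure are *atoms*. An *object* is an atom or a finite set of objects, and atoms have no members. An object is *pure* if it is not an atom and no atom occurs in its transitive closure. Pure objects encode numbers and strings. Tuples are encoded by iterated Kuratowski pairs.

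*Terms* are built from the following.

- Variables, the constants $\emptyset$ and $\mathsf{Atoms}$, and a constant for the set of tuples of each input relation.
- The operations $\mathsf{Pair}(x,y)=\{x,y\}$, $\mathsf{Union}(x)=\bigcup_{y\in x}y$ and $\mathsf{Card}(x)=|x|$. Also $\mathsf{TheUnique}(x)$, which is $y$ if $x=\{y\}$ and $\emptyset$ otherwise.
- The tests $x=y$ and $x\in y$, with values $0$ and $1$.
- *Built-in functions* from pure objects to pure objects, which return $\emptyset$ on all other arguments.
- Comprehensions $\{\tau_1(v):v\in\tau_0:\tau_2(v)\}$, which collect $\tau_1(v)$ over the members $v$ of $\tau_0$ with $\tau_2(v)=1$.

In CPT the only built-in functions are the Boolean connectives. Our lower bounds allow arbitrary ones.

A *program* consists of terms $\mathsf{step},\mathsf{halt},\mathsf{out}$ in one free variable. Its states are $x_0=\emptyset$ and $x_{i+1}=\mathsf{step}(x_i)$. At the first $i$ with $\mathsf{halt}(x_i)=1$ it returns $\mathsf{out}(x_i)$, which we require to be pure.

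Evaluating an operation evaluates its arguments. Evaluating a comprehension evaluates $\tau_0$, then $\tau_2$ on every member, and $\tau_1$ on the members that pass.

**Definition 7 (Cost).** An *evaluation* of a run is a triple $(i,\tau,\alpha)$ such that, in round $i$, the subterm occurrence $\tau$ is evaluated under the assignment $\alpha$ to the variables in its scope. An object is *active* if it is an atom, an input relation or the value of an evaluation, or lies in the transitive closure of one of these. The *cost* is the number of evaluations plus the number of active objects.

The usual definition of CPT charges only for rounds and for objects stored in states. For each program the two measures are polynomially related, so they define the same class. To speak of exponents one must charge for evaluations, since otherwise nested comprehensions test any fixed query for free. The cost is always at least the size of the input, so all exponents are at least $1$.

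Automorphisms of the input act on objects and commute with all terms. This gives the following.

**Observation 8.** *Automorphisms of the input fix every state, and permute the evaluations and the active objects. Hence the orbit of an active object, or of the assignment of an evaluation, has size at most the cost. An automorphism that fixes $\alpha$ also fixes the value of $(i,\tau,\alpha)$.*

### 2.3 Routing Capacity

Let $F$ be a graph or hypergraph. Two vertices are adjacent if they lie in a common edge. A walk *meets* an edge if it contains one of its vertices.

**Definition 9.** A *random route* in $F$ draws vertices $u,v$ independently from a common distribution, and then draws a $u$–$v$ walk from a distribution depending on $(u,v)$. Its *congestion* is the largest probability with which the walk meets any one vertex or edge. The *routing capacity* $\rho(F)\ge1$ is the supremum of the reciprocals of the congestions. For empty $F$ we set $\rho(F)=1$.

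This is a variant of the flow parameters in [Mar10, CDNW24]. A *routing of $K_t$ with load $s$* consists of a map $\phi:[t]\to V(F)$ and a $\phi(p)$–$\phi(q)$ walk $P_{pq}$ for each edge $pq$ of $K_t$, such that each vertex and each edge of $F$ is met by at most $s$ of the walks.

**Lemma 10.** *If $1\le r<\rho(F)$, then for all large $t$ there is a routing of $K_t$ with load $t^2/r$.*

*Proof.* Draw the vertices $\phi(p)$, and then the walks, independently from a random route of congestion at most $1/r$. The number of walks meeting a given vertex or edge has mean at most $t^2/(2r)$. Its variance is $O(t^3)$, because the walks of disjoint pairs are independent. Apply Chebyshev's inequality and a union bound. ∎

**Lemma 11.**

- *(a) A graph of treewidth $w\ge2$ has routing capacity $\Omega(w/\log w)$.*
- *(b) We have $\rho(K_k)\ge k/4$. A graph with a $k\times k$ grid minor also has routing capacity at least $k/4$.*
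- *(c) A hypergraph without isolated vertices and of submodular width $w$ has routing capacity $\Omega(w^{1/4})$.*

*Proof.* (a) There are a set $W$ of at least $w/3$ vertices and a unit flow between each ordered pair in $W$, such that the total flow through any vertex is $O(w\log w)$. This is from [GM09], in the form stated in [HKPS20, Lemma 4.1]. Choose $u,v\in W$ uniformly, and a path from their flow.

(b) In $K_k$, choose $u,v$ uniformly and use the walk $u,v$. In the grid, choose $(i,i)$ and $(j,j)$ uniformly on the diagonal, and follow row $i$ and then column $j$. In both cases each vertex is met with probability at most $2/k$. For a grid minor, route the walks through the branch sets.

(c) Marx [Mar13, Sections 5 and 6] proves that the following exist, for some $k=\Omega(\sqrt w)$ and $\varepsilon=\Omega(k^{-3/2})$; see also [BV25, Section 6].

- Non-negative vertex weights $\nu$ with $\nu(f)\le1$ for each edge $f$.
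- Disjoint cliques $C_1,\dots,C_k$ with $\nu(C_i)\ge1/2$.
- Flows of value $\varepsilon$ between all pairs of these cliques, such that the paths meeting any edge have total weight at most $1$.

Choose $i$ uniformly, and then $u\in C_i$ with probability proportional to $\nu$. Choose $v\in C_j$ in the same way. If $i=j$, use the walk $u,v$. Otherwise put $u$ and $v$ at the two ends of a path drawn from the flow between $C_i$ and $C_j$.

An edge contains $u$ with probability at most $2/k$, and likewise for $v$. It meets the middle path with probability at most $2/(\varepsilon k^2)$. So the congestion is $O(k^{-1/2})$. ∎

## 3 Upper Bound on the Choiceless Exponent

The usual dynamic programme (see [CM15, DRW19]) makes no choices in the input graph.

**Theorem 12.** *If $\Gamma(H,X)$ has treewidth at most $w$, where $w\ge1$, then a CPT program counts the answers to $(H,X)$ at cost $(|V(H)|\,n)^{O(w)}$. For each $w$, one program does this for all such queries.*

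*Proof.* The query is a string, so the program can compute a tree decomposition of $\Gamma(H,X)$ of width at most $w$ by an ordinary algorithm.

For each component $C$ of $H-X$, restrict the decomposition to $C\cup N(C)$ and root it at a bag containing the clique $N(C)$. A bottom-up pass computes the relation $R_C$ of those assignments to $N(C)$ that extend to $C$. A second pass, over the decomposition restricted to $X$, counts the assignments to $X$ that respect $H[X]$ and every $R_C$.

Each table has at most $n^{w+1}$ rows, holds binary numbers with $O(|V(H)|\log n)$ digits, and is formed by comprehension from earlier tables. To sum over an unordered set of rows, use $\mathsf{Card}$ to count, for each binary position, the rows having a $1$ there. The remaining arithmetic is on pure objects. ∎

## 4 Lower Bound on the Choiceless Exponent

This section proves the following bound.

**Theorem 13.** *Let $(H,X)$ be a constituent of a quantum query $Q$, and let $F$ be $H$ or $\Gamma(H,X)[X]$. Then $\kappa(Q)\ge\rho(F)/20000$.*

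Sections 4.1–4.4 construct pairs of structures that cheap programs cannot distinguish. Sections 4.5 and 4.6 find among them a pair that $Q$ does distinguish.

### 4.1 Labelled Parity Systems

Fix $t\ge30$ and $m\ge1$. We call the vertices of $K_t$ *nodes* and its edges *wires*. Let $\Delta$ be the set of triangles, and $\delta(p)$ the set of wires at a node $p$. We identify sets of wires, including triangles, with vectors over $\mathbb F_2$. For such a vector $z$, let $(\partial z)_p=\sum_{e\in\delta(p)}z_e$. Let $A=\ker\partial$ be the cycle space.

A *value* of a wire $e$ is a tuple $(y,(x_T)_{T\ni e})$. It consists of a *bit* $y\in\mathbb F_2$ and a *label* $x_T\in\mathbb F_2^m$ for each triangle $T$ containing $e$. A wire has $2^{1+m(t-2)}\le2^{mt}$ values. A *window* on a set $D$ of wires gives a value to each wire of $D$.

Let $c^0\in\mathbb F_2^t$ be zero, and let $c^1$ be the indicator vector of node $1$. For $\beta\in\{0,1\}$, a window on $D\supseteq\delta(p)$ *passes the $\beta$-test at $p$* if:

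- for every triangle $T$ at $p$, its two wires at $p$ carry the same label $x_T$; and
- the bits of the wires at $p$ sum to $c^\beta_p$.

**Definition 14 (Schemes).** A *scheme* has a finite set of *sorts*, and each sort has a set of wires called its *scope*. For each relation symbol, the scheme lists some *permitted* tuples of sorts. For each permitted tuple it gives a Boolean combination of conditions of two kinds:

- two given entries have the same value on a given wire in both their scopes;
- a given entry, whose scope contains $\delta(p)$, passes the test at $p$.

The scheme defines structures $\mathfrak A_m^0$ and $\mathfrak A_m^1$ on the same atoms. These are the pairs $(i,\omega)$ with $i$ a sort and $\omega$ a window on its scope. A tuple is in a relation of $\mathfrak A_m^\beta$ if its sorts are permitted and their condition holds, using $\beta$-tests.

The *width* is the largest size of a scope, or of the union of the scopes in a permitted tuple. A *graph scheme* is a scheme whose structures are all simple graphs.

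**Theorem 15.** *Consider a scheme of width at most $t^2/10^4$. If a program halts on $\mathfrak A_m^0$ at cost at most $2^{mt^3/10^4}$, then it halts on $\mathfrak A_m^1$ with the same output.*

We fix such a scheme until the end of Section 4.4.

### 4.2 Small Orbits Have Small Supports

Let $\Lambda=(\mathbb F_2^m)^\Delta$. Define a group $\mathcal G$ on $\Lambda\times\Lambda\times A$ by
$$(\sigma,\lambda,a)(\sigma',\lambda',a')=\Big(\sigma+\sigma',\ \lambda+\lambda',\ a+a'+\sum_{T\in\Delta}\langle\lambda_T,\sigma'_T\rangle\,T\Big).$$
The subgroup $A$ is central, and the commutator of these two elements is
$$\sum_{T\in\Delta}\big(\langle\lambda_T,\sigma'_T\rangle+\langle\lambda'_T,\sigma_T\rangle\big)\,T\ \in A. \tag{1}$$
The element $(\sigma,\lambda,a)$ acts on the values of a wire $e$ by
$$(y,(x_T)_T)\ \longmapsto\ \Big(y+a_e+\sum_{T\ni e}\langle\lambda_T,x_T\rangle,\ (x_T+\sigma_T)_T\Big).$$
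It therefore acts on windows, atoms and objects.

This action preserves equality of values and agreement of labels. If the labels at $p$ agree, it also preserves the sum of the bits at $p$. Indeed $(\partial a)_p=0$, and each triangle at $p$ contributes twice. So $\mathcal G$ acts on $\mathfrak A_m^0$ by automorphisms.

For an object or an assignment $x$, let $M(x)$ be the set of triangles that, as elements of $A$, do not fix $x$.

**Lemma 16.** *We have $|M(x)|\le\frac2m\log_2|\mathcal Gx|$.*

*Proof.* Let $S$ be the stabiliser of $x$ in $\mathcal G$. Its image $\bar S$ in $\Lambda\times\Lambda$ is a subspace. Let $L$ be the space of linear maps $\chi:A\to\mathbb F_2$ that vanish on $S\cap A$. Write $|\chi|$ for the number of triangles with $\chi(T)=1$.

Applying $\chi\in L$ to (1) gives an alternating form on $\Lambda\times\Lambda$ of rank $2m|\chi|$. This form vanishes on $\bar S\times\bar S$, since commutators of elements of $S$ lie in $S\cap A$. Thus $\bar S$ has codimension at least $m|\chi|$, and $|\mathcal Gx|\ge2^{m|\chi|}$.

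For each $T\in M(x)$, exactly half of the maps in $L$ have $\chi(T)=1$. Hence some $\chi\in L$ has $|\chi|\ge|M(x)|/2$. ∎

Call $x$ *thin* if $|M(x)|\le t^3/5000$. For thin $x$, call a wire *heavy* if it lies in at least $t/4$ triangles of $M(x)$. Call a node *heavy* if it is incident with at least $t/10$ heavy wires. The *support* $D(x)$ consists of the heavy wires and all wires at heavy nodes.

**Lemma 17.** *Let $x$ be thin.*

- *(a) We have $|D(x)|<t^2/12$.*
- *(b) Every $a\in A$ that vanishes on $D(x)$ fixes $x$.*
- *(c) If every element of $A$ that fixes $x$ also fixes $x'$, then $x'$ is thin and $D(x')\subseteq D(x)$. In particular, $D(ax)=D(x)$ for $a\in A$.*
- *(d) If $x$ is an atom, then $D(x)$ contains its scope.*

*Proof.* (a) The number $h$ of heavy wires is at most $12|M(x)|/t\le0.0024\,t^2$. There are at most $20h/t<t/10$ heavy nodes. So $|D(x)|\le21h<t^2/12$.

(b) First let $pqr$ be a triangle avoiding $D(x)$. Fewer than $3t/4\le t-3$ nodes form a triangle of $M(x)$ with one of its wires. So there is a fourth node $u$ such that $pqu$, $qru$ and $pru$ all fix $x$. Their sum is $pqr$, which therefore fixes $x$.

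It remains to show that the triangles of $K_t-D(x)$ span its cycle space. A non-heavy node is incident with fewer than $t/5$ wires of $D(x)$. As $4+4t/5<t$, any four non-heavy nodes have a common neighbour in $K_t-D(x)$.

Now let $a\ne0$ be in this cycle space, and take a simple cycle contained in $a$. Its nodes are not heavy. If it is a triangle, subtract it. Otherwise take four consecutive nodes $p_1,\dots,p_4$ on it and a common neighbour $u$, and add $up_1p_2+up_2p_3+up_3p_4$. This removes three wires and adds at most two. In both cases $a$ gets smaller, and we conclude by induction.

(c) We have $M(x')\subseteq M(x)$, and the definition of $D$ is monotone in $M$. Since $A$ is abelian, $x$ and $ax$ have the same stabiliser in $A$.

(d) All $t-2$ triangles on a wire in the scope flip the bit of that wire. So the wire is heavy. ∎

### 4.3 Transferring Objects

Call a set $D$ of wires *small* if $|D|<t^2/4$. A union of three supports is small, and we never need more than three.

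For small $D$, the graph $K_t-D$ has a component $B(D)$ with more than $t/2$ nodes. Otherwise every node would be incident with at least $t/2$ wires of $D$. We say that a vector $z$ of wires *fits* $D$ if $\partial z+c^1$ vanishes outside $B(D)$. Informally, $z$ moves the parity defect into the large component. The zero vector fits $\emptyset$.

If $z$ fits $D\subseteq D'$, a *continuation of $z$ from $D$ to $D'$* is a vector that fits $D'$ and agrees with $z$ on $D$.

**Lemma 18.** *Let $D\subseteq D'$ be small.*

- *(a) Every vector that fits $D'$ fits $D$.*
- *(b) Every vector that fits $D$ has a continuation from $D$ to $D'$.*
- *(c) If $z,z'$ fit $D'$ and agree on $D$, then $z'=z+a$ on $D'$ for some $a\in A$ that vanishes on $D$.*

*Proof.* Part (a) holds because $B(D')\subseteq B(D)$. For the other parts, recall that every even set of nodes in a connected graph is $\partial b$ for some set $b$ of its edges.

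For (b), choose $p\in B(D')$. The vector $\partial z+c^1+\mathbf 1_p$ has even weight and is supported on $B(D)$. So it equals $\partial b$ for some $b$ avoiding $D$. Take $z+b$.

For (c), the vector $\partial(z+z')$ has even weight and is supported on $B(D')$. So it equals $\partial b$ for some $b$ avoiding $D'$. Take $a=z+z'+b$. ∎

An object is *tame* if it and all members of its transitive closure are thin. For tame $x$ and $z$ fitting $D(x)$, we define the *transfer* $z*x$ by recursion. If $x$ is an atom, $z*x$ is obtained by adding $z_e$ to the bit of each wire $e$ in its scope. If $x$ is a set, then
$$z*x=\{\,z'*y:\ y\in x,\ z'\text{ a continuation of }z\text{ from }D(x)\text{ to }D(x)\cup D(y)\,\}.$$

**Lemma 19.** *Let $x,y$ be tame, and let $z$ fit $D(x)$.*

- *(a) The object $z*x$ depends only on $x$ and the restriction of $z$ to $D(x)$. For $a\in A$ we have $(z+a)*x=z*(ax)$.*
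- *(b) Let $x$ be a set, and let $z$ fit a union $D\supseteq D(x)$ of at most two supports. Then*
$$z*x=\{\,z'*u:\ u\in x,\ z'\text{ a continuation of }z\text{ from }D\text{ to }D\cup D(u)\,\}.$$
- *(c) If $z$ fits $D(x)\cup D(y)$, then $z*x=z*y$ if and only if $x=y$, and $z*x\in z*y$ if and only if $x\in y$.*
- *(d) If $x$ is a set, then $|z*x|=|x|$.*
- *(e) If $x$ is pure, then $z*x=x$. Otherwise $z*x$ is not pure.*

*Proof.* (a) The first statement follows from the definition and Lemma 17(d). The second is clear for atoms. For sets it follows by induction, since adding $a$ maps the continuations of $z$ bijectively to those of $z+a$, and $A$ preserves supports.

(b) The inclusion $\supseteq$ follows from Lemma 18(a). Conversely, take a member $z_0*u$ of $z*x$ as in the definition. Continue $z_0$ from $D(x)\cup D(u)$ to $D\cup D(u)$, obtaining $z_1$. Continue $z$ from $D$ to $D\cup D(u)$, obtaining $z_2$.

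These two vectors agree on $D(x)$. By Lemma 18(c), $z_1=z_2+a$ on $D\cup D(u)$ for some $a\in A$ vanishing on $D(x)$. By Lemma 17(b), $ax=x$, so $au\in x$. Now $z_0*u=z_1*u=z_2*(au)$ and $D(au)=D(u)$, as required.

(c) The two "if" statements follow from the definition. We prove the converses together, by induction on the sum of the ranks of $x$ and $y$. Put $D=D(x)\cup D(y)$.

Suppose that $z*x\in z*y$. By (b), $z*x=z'*u$ for some $u\in y$ and some continuation $z'$ of $z$ from $D$ to $D\cup D(u)$. Thus $z'*x=z'*u$, and $x=u$ by induction.

Suppose that $z*x=z*y$. Transfers of atoms are atoms and transfers of sets are sets. If both objects are atoms, they are clearly equal. If both are sets, take $u\in x$ and continue $z$ from $D$ to $D\cup D(u)$, obtaining $z'$. Then $z'*u\in z'*x=z'*y$, so $u\in y$ by induction. By symmetry $x=y$.

(d) For each set $D'$ of the form $D(u)$ with $u\in x$, fix one continuation $z_{D'}$ of $z$ from $D(x)$ to $D(x)\cup D'$. We claim that $u\mapsto z_{D(u)}*u$ is a bijection from $x$ to $z*x$.

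Any member $z'*u$ of $z*x$ equals $z_{D(u)}*(au)$ for some $a$ fixing $x$, by Lemma 18(c) and (a). So the map is surjective.

Suppose that $u_1$ and $u_2$ have the same image. Continue $z_{D(u_1)}$ and $z_{D(u_2)}$ to $D(x)\cup D(u_1)\cup D(u_2)$, obtaining $z_1$ and $z_2$. On this set $z_2=z_1+a$ for some $a\in A$. Hence $z_1*u_1=z_1*(au_2)$, and $u_1=au_2$ by (c). It follows that $D(u_1)=D(u_2)$. So the same vector was used for both, and $u_1=u_2$ by (c).

(e) Both statements follow by induction on rank, since continuations exist. ∎

### 4.4 Transferring Computations

*Proof of Theorem 15.* By Observation 8 and Lemma 16, every active object of the run on $\mathfrak A_m^0$ is tame, and the assignment of every evaluation is thin.

Consider an evaluation $(i,\tau,\alpha)$ with value $x$, and put $D=D(\alpha)$. By Observation 8 and Lemma 17(c), $D$ contains the supports of $x$ and of all entries of $\alpha$. So if $z$ fits $D$, then $z*x$ is defined, and so is the entrywise transfer $z*\alpha$.

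**Claim.** *If $z$ fits $D$, then the value of $\tau$ in $\mathfrak A_m^1$ under $z*\alpha$ is $z*x$.*

We use induction on $\tau$. Note that $D$ also contains the supports of the values of all arguments of $\tau$ that are evaluated under $\alpha$.

*Simple operations.* Variables and $\emptyset$ are immediate. The transfer of $\mathsf{Atoms}$ is a set of atoms of the same size, so it is $\mathsf{Atoms}$. Lemma 19(b) gives $z*\{x_1,x_2\}=\{z*x_1,z*x_2\}$ whenever $D$ contains the three supports involved. This handles $\mathsf{Pair}$ and, together with Lemma 19(d), $\mathsf{TheUnique}$. The tests, $\mathsf{Card}$ and the built-in functions are handled by Lemma 19(c)–(e).

*Input relations.* Let $R^0$ and $R^1$ be the two interpretations of a relation symbol. Let $\bar v$ be any tuple of atoms with permitted sorts. A triangle moves $\bar v$ exactly if it meets the scope of an entry. By the width bound, $\bar v$ is therefore tame, and $D(\bar v)$ depends only on its sorts and contains their scopes.

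Let $z'$ fit $D(\bar v)$. By the rule for pairs, $z'*\bar v$ is obtained by adding $z'$ to the bits of every entry. This preserves labels and equality of values. If a condition tests an entry at $p$, then $\delta(p)\subseteq D(\bar v)$. Thus $p\notin B(D(\bar v))$ and $(\partial z')_p=c^1_p$. So the entry passes the $0$-test exactly if its transfer passes the $1$-test.

Therefore $\bar v\in R^0$ if and only if $z'*\bar v\in R^1$. Adding $z'$ is a bijection on the tuples with given sorts, and $D(R^0)=\emptyset$. We conclude that $z*R^0=R^1$.

*Union.* Let $x=\mathsf{Union}(x_1)$. Apply Lemma 19(b) twice. The members of $\mathsf{Union}(z*x_1)$ are the objects $z'*u$ with $u\in y\in x_1$ and $z'$ a continuation of $z$ from $D$ to $D\cup D(y)\cup D(u)$. By Lemmas 18(a), 18(b) and 19(a), omitting $D(y)$ from this description gives the same objects. By Lemma 19(b) they form $z*x$.

*Comprehension.* Let $\tau=\{\tau_1(v):v\in\tau_0:\tau_2(v)\}$, and let $x'$ be the value of $\tau_0$. For $y\in x'$, the extended assignment $(\alpha,y)$ belongs to an evaluation. So it is thin, and $D(\alpha,y)\supseteq D\cup D(y)$.

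By induction, $\tau_0$ has the value $z*x'$ in $\mathfrak A_m^1$. By Lemmas 18 and 19(b), its members are the objects $z'*y$ with $y\in x'$ and $z'$ a continuation of $z$ from $D$ to $D(\alpha,y)$. For these vectors $z'*\alpha=z*\alpha$.

By induction again, $z'*y$ passes $\tau_2$ exactly if $y$ does. In that case $\tau_1$ has the value $z'*u_y$, where $u_y$ is its value in the original run. Since $D(\alpha,y)\supseteq D\cup D(u_y)$, we get the same objects $z'*u_y$ by letting $z'$ range over the continuations to $D\cup D(u_y)$. By Lemma 19(b) they form $z*x$. This proves the claim.

Every state $x_i$ is fixed by $\mathcal G$, so its support is empty. Apply the claim with $z=0$. By induction on $i$, the states on $\mathfrak A_m^1$ are the objects $0*x_i$. The halting tests agree, and so do the outputs, by Lemma 19(e). ∎

### 4.5 The Colourful Case

Fix a routing of $K_t$ in $F$ with load $s<\binom t2$. For $v\in V(F)$, let $D_v$ be the set of wires whose walks contain $v$. Then $|D_v|\le s$ and $\delta(p)\subseteq D_{\phi(p)}$. An isolated vertex has $D_v=\emptyset$, since otherwise it would lie on all the walks.

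A window on $D_v$ is *legal* if it passes the tests at all nodes $p$ with $\phi(p)=v$. Two windows *agree* if they have the same values on all common wires. A *solution* is a choice of a legal window for each $v$, such that the windows of adjacent vertices agree.

**Observation 20.** *There is a solution for $\beta=0$, and none for $\beta=1$.*

Indeed, for $\beta=0$ take all values to be zero. In any solution, the bit of a wire is constant along its walk. So the parity equations sum to $0=\sum_pc_p^\beta$.

An *$H$-coloured* graph is a graph $G$ with a homomorphism $\mathrm{col}:G\to H$. Let $\mathrm{cp}(G)$ be the number of answers to $(H,X)$ that extend to a homomorphism $h$ with $\mathrm{col}\circ h=\mathrm{id}$. In an $H$-coloured scheme, the colour of an atom depends only on its sort.

**Lemma 21.** *Let $F$ be $H$ or $\Gamma(H,X)[X]$. There is a finite list of $H$-coloured graph schemes, with scopes of size at most $s$, such that for every $m$ one of them has $\mathrm{cp}(\mathfrak A_m^0)\ne\mathrm{cp}(\mathfrak A_m^1)$.*

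*Proof.* Suppose first that $F=H$. Take one sort of colour $v$ and scope $D_v$ for each $v\in V(H)$. Join two atoms of adjacent colours if both are legal and they agree. The homomorphisms with $\mathrm{col}\circ h=\mathrm{id}$ are the solutions, so Observation 20 applies.

Now suppose that $F=\Gamma(H,X)[X]$. For each set $J$ of components of $H-X$ we define a scheme. Each $x\in X$ has one sort, with scope $D_x$. Along the edges of $H[X]$ we join legal atoms that agree. Each component $C$ of $H-X$ is treated as follows.

- If $C\notin J$, each $y\in C$ has one sort with empty scope, and hence one atom. This atom is joined to all legal atoms of adjacent colours in $X$, and to the atoms of adjacent colours in $C$.
- If $C\in J$, each $y\in C$ has a sort $(y,u,v)$ with scope $D_u\cap D_v$ for every ordered pair of distinct $u,v\in N(C)$. Atoms of adjacent colours in $C$ are joined if they have the same pair $(u,v)$ and the same window. An atom of sort $(y,u,v)$ is joined to each legal atom of an adjacent colour $x\in X$, with two restrictions: if $x=u$ the windows must agree, and if $x=v$ they must not agree.

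Since $C$ is connected, a colour-preserving extension to $C\in J$ uses one pair $(u,v)$ and one window throughout. For legal windows on $N(C)$, such an extension therefore exists exactly if two of those windows disagree.

Thus, for the scheme of $J$, the number $\mathrm{cp}$ counts the choices of legal windows that agree along $H[X]$ and have a disagreeing pair in $N(C)$ for every $C\in J$. By inclusion–exclusion, the sum of these numbers with signs $(-1)^{|J|}$ is the number of solutions for $F$. By Observation 20 this sum depends on $\beta$, so one of its terms does. ∎

### 4.6 Proving the Lower Bound

Let $G$ be $H$-coloured. For a vector $\zeta=(\zeta_x)_{x\in X}$ of positive integers, let $G^\zeta$ be obtained by replacing each vertex of colour $x\in X$ by $\zeta_x$ non-adjacent twins. Put $\zeta_v=1$ for $v\notin X$. For every query $\varphi'=(H',X')$,
$$\varphi'(G^\zeta)=\sum_{f}\ \prod_{x'\in X'}\zeta_{\mathrm{col}(f(x'))}, \tag{2}$$
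where $f$ ranges over the answers to $\varphi'$ in $G$.

The next lemma is known [CM16, DRW19]. We prove it in the generality that we need.

**Lemma 22.** *Pairwise non-isomorphic counting minimal queries define linearly independent functions.*

*Proof.* Let the queries be $\varphi_i=(H_i,X_i)$. Write $i\succeq j$ if some homomorphism $H_i\to H_j$ maps $X_i$ onto a superset of $X_j$. This relation is transitive. If $i\succeq j\succeq i$, then $|X_i|=|X_j|$ and both composite maps are automorphisms by Lemma 5. So the two queries are isomorphic and $i=j$.

Given a non-trivial linear dependence, choose $j$ maximal among its terms. Evaluate the dependence on the graphs $H_j^\zeta$, where $H_j$ is coloured by the identity. By (2), the polynomial $\varphi_i(H_j^\zeta)$ has a monomial divisible by $\prod_{x\in X_j}\zeta_x$ exactly if $i\succeq j$. So only $\varphi_j$ contributes such monomials, a contradiction. ∎

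**Lemma 23.** *Let $\varphi=(H,X)$ be a constituent of $Q$, and let $F$ and $s$ be as in Lemma 21. There is a finite list of graph schemes, with scopes of size at most $s$, such that for every $m$ one of them has $Q(\mathfrak A_m^0)\ne Q(\mathfrak A_m^1)$.*

*Proof.* By (2), the coefficient of $\prod_{x\in X}\zeta_x$ in $\varphi(G^\zeta)$ counts the answers $f$ for which $\mathrm{col}\circ f$ is a permutation of $X$. If $h$ extends such an answer, then $\pi=\mathrm{col}\circ h$ is an automorphism by Lemma 5, and $h\circ\pi^{-1}$ preserves colours. Conversely, composing a colour-preserving homomorphism with an automorphism that preserves $X$ gives such an answer.

So this coefficient is $\mathrm{cp}(G)$ times the number of permutations of $X$ that extend to automorphisms of $H$. The polynomial has degree at most $|X|$. Hence, if two coloured graphs have different values of $\mathrm{cp}$, then their clones have different values of $\varphi$ for some $\zeta\in\{1,\dots,|X|+1\}^X$.

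Next write $Q=\sum_id_i\varphi_i$. By Lemma 22, the $\varphi_i$ are already linearly independent on some finite set $\mathcal B$ of graphs. Answer counts are multiplicative under the tensor product $\otimes$. So
$$Q(G_0\otimes B)-Q(G_1\otimes B)=\sum_id_i\big(\varphi_i(G_0)-\varphi_i(G_1)\big)\varphi_i(B).$$
If $\varphi(G_0)\ne\varphi(G_1)$, this is non-zero for some $B\in\mathcal B$.

Both constructions can be performed on schemes without changing scopes. Cloning duplicates sorts. The tensor product replaces each sort $i$ by the sorts $(i,b)$ with $b\in V(B)$, and permits a pair only if its second components are adjacent. Apply all choices of $\zeta$ and $B$ to the list from Lemma 21. ∎

*Proof of Theorem 13.* Since $\kappa(Q)\ge1$, we may assume that $\rho(F)>20000$. Choose $r$ with $20000\le r<\rho(F)$. By Lemma 10, fix $t\ge30$ and a routing with load $s=t^2/r$.

The schemes of Lemma 23 have width at most $2s\le t^2/10^4$. Their graphs have $n=O(2^{smt})$ vertices, where the implied constant does not depend on $m$.

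Suppose that a program computes $Q$ at cost $O(n^\kappa)$. For every $m$ it distinguishes the two graphs of one of these schemes. By Theorem 15, its cost on the first of them exceeds $2^{mt^3/10^4}$. Letting $m\to\infty$ gives $\kappa st\ge t^3/10^4$, that is, $\kappa\ge r/10^4$. Let $r$ tend to $\rho(F)$. ∎

## 5 Main Result and Consequences

We can now combine the two bounds.

**Theorem 1 (restated).** *Every quantum query $Q$ with $w=\mathsf{hsew}(Q)\ge2$ satisfies $a\,w/\log w\le\kappa(Q)\le b\,w$, for absolute constants $a,b>0$.*

*Proof.* For the upper bound, apply Theorem 12 to each constituent. For the lower bound, choose a constituent $(H,X)$ whose extension has treewidth $w$. By Lemma 6, one of $H$ and $\Gamma(H,X)[X]$ has treewidth at least $(w-1)/2$. Its routing capacity is $\Omega(w/\log w)$ by Lemma 11(a), or trivially if $w$ is bounded. Apply Theorem 13. ∎

### 5.1 WL-Dimension and Choiceless Polynomial Time

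*Proof of Corollary 2.* Theorem 12 shows that (1) implies (2). A CPT program has polynomial cost, and we may hard-wire any one query into it. So (2) implies (3). Theorem 1 shows that (3) implies (1). The final statement follows from the main theorem of [GGR24]. ∎

### 5.2 Cliques, Stars and Dominating Sets

*Proof of Corollary 3.* The upper bounds follow from Theorem 12 or by exhaustive search.

Detecting a $k$-clique is the counting minimal query $(K_k,\emptyset)$. The number of induced copies of any $k$-vertex graph is a quantum query having $(K_k,V(K_k))$ as a constituent [CDM17]. The $k$-star query $\exists y\bigwedge_{i\le k}E(x_i,y)$ is counting minimal and has $\Gamma[X]=K_k$. In all these cases, Theorem 13 and Lemma 11(b) give the exponent $\Omega(k)$.

For dominating sets, [GGR24] gives a quantum query $Q$, with the $k$-star as a constituent, such that the complement of any $n$-vertex graph $G$ has
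$$\binom nk-\frac{Q(G)}{k!}$$
dominating sets of size $k$. Graph schemes are closed under complementation, with the same scopes: permit all pairs of sorts, negate adjacency, and require two atoms of the same sort to differ on some wire. The two graphs of a scheme have the same number of vertices. So the proof of Theorem 13 applies to the complements of the schemes from Lemma 23.

Finally, suppose that $\Gamma(H,X)$ has treewidth $w$ and excludes a fixed minor. By Lemma 6, one of its subgraphs $H$ and $\Gamma(H,X)[X]$ has treewidth at least $(w-1)/2$. Graphs excluding a fixed minor contain a grid minor whose side is linear in their treewidth [DH08]. Apply Lemma 11(b) and Theorem 13. ∎

### 5.3 Join Queries of Unbounded Arity

*Proof of Theorem 4.* By Lemma 11(c), it suffices to prove $\kappa\ge\rho(F)/10^4$. As $\kappa\ge1$, we may take $r$ with $10^4\le r<\rho(F)$. Fix a routing of $K_t$, with $t\ge30$, of load $s=t^2/r$.

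Take one sort with scope $D_v$ for each vertex $v$. For each edge $f$, permit only the tuple of sorts $(v)_{v\in f}$, and require its windows to be legal and to agree pairwise. At most $s$ walks meet $f$, so the scheme has width at most $s\le t^2/10^4$. A tuple in a relation is determined by one window on at most $s$ wires. Thus $N=O(2^{smt})$.

The join query holds exactly if there is a solution. By Observation 20, it holds in $\mathfrak A_m^0$ and fails in $\mathfrak A_m^1$. Theorem 15 gives $\kappa st\ge t^3/10^4$ as $m\to\infty$, so $\kappa\ge r/10^4$. Let $r$ tend to $\rho(F)$. ∎
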